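# Multiplicative and uniform approximation on affine subspaces of $\mathbb R^n$

Claude

*Autonomous unpublished manuscript*

**Keywords:** Diophantine approximation, strong extremality, singular vectors, geometry of numbers.

**Abstract.** To an affine subspace $L$ of $\mathbb R^n$ we attach an exponent $\kappa^\times(L)$ which measures how small one affine form with integer coefficients can be along the whole of $L$. We first prove that almost every point of $L$, or of a nondegenerate submanifold of $L$, has multiplicative exponent $\max(n,\kappa^\times(L))$, and we obtain the same formula for all weighted exponents. This classifies the strongly extremal affine subspaces in every codimension. We then determine the joint spectrum of the ordinary and multiplicative exponents, and the Hausdorff dimension of the set of subspaces which are extremal but not strongly extremal. These results answer a question raised by Kleinbock in 2003. Finally, we show that the analogous criterion for singular vectors, known in special cases by work of Datta and Xu, is true in codimension at most $2$ and false in every larger codimension.

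## 1. Introduction

This paper concerns Diophantine approximation on manifolds contained in a proper affine subspace. We recall the classical exponents, state the problems and the known results, and then give our theorems.

Throughout, $n\ge2$, $\|\cdot\|$ is the Euclidean norm and $|\cdot|$ is the supremum norm.

### 1.1 Classical exponents

For $y\in\mathbb R^n$ and $x=(p,q)\in\mathbb R\times\mathbb R^n$, put
$$\ell_y(x)=p+q\cdot y,\qquad \Pi(q)=\prod_{i=1}^n\max(1,|q_i|).$$
The exponents $\omega(y)$ and $\omega^\times(y)$ are the suprema of the $v>0$ for which, respectively,
$$|\ell_y(x)|\le\max(1,|q|)^{-v},\qquad |\ell_y(x)|\le \Pi(q)^{-v/n}$$
has infinitely many solutions $x\in\mathbb Z^{n+1}$. Dirichlet's theorem and the inequalities $|q|\le\Pi(q)\le|q|^n$ for $q\in\mathbb Z^n\smallsetminus\{0\}$ give
$$n\le\omega(y)\le\omega^\times(y)\le n\,\omega(y).\tag{1}$$
A submanifold is *extremal* if $\omega=n$ almost everywhere on it, and *strongly extremal* if $\omega^\times=n$ almost everywhere on it.

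We treat both exponents, and the weighted ones, together.

**Definition 1.1.** A *gauge* is a continuous function $F:[0,\infty)^n\to[0,\infty)$, homogeneous of degree $1$ and nondecreasing in each variable, whose minimum on the simplex $t_1+\dots+t_n=1$ is $1$. We put
$$H_F(q)=\exp F(\log^+|q_1|,\dots,\log^+|q_n|).$$
Then $\omega_F(y)$ is the supremum of the $v>0$ such that $|\ell_y(x)|\le H_F(q)^{-v/n}$ for infinitely many $x\in\mathbb Z^{n+1}$.

The gauges $n\max t_i$ and $\sum t_i$ give $\omega$ and $\omega^\times$. For positive weights $r_i$ of sum $1$, the gauge $\max(t_i/r_i)$ gives the weighted exponent. We always have $H_F\ge\Pi$.

### 1.2 Approximation on affine subspaces

Let $L$ be an affine subspace of dimension $d\ge1$ and codimension $m=n-d\ge 1$. A smooth map into $L$ is *nondegenerate in $L$* at a point if its partial derivatives of positive order there span the direction of $L$. A submanifold is nondegenerate in $L$ if its parametrizations are so almost everywhere. Every connected analytic manifold is nondegenerate in its affine span.

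The equations of $L$ form the $m$-dimensional vector space
$$N(L)=\{x\in\mathbb R^{n+1}:\ell_y(x)=0\text{ for all }y\in L\}.$$
Let $\delta(x)=\delta_L(x)$ be the distance from $x$ to $N(L)$.

**Definition 1.2.** The exponent $\kappa_F(L)\in[0,\infty]$ is the supremum of the $v>0$ such that $\delta(x)\le H_F(q)^{-v/n}$ for infinitely many $x\in\mathbb Z^{n+1}$. For the first two gauges above we write $\kappa(L)$ and $\kappa^\times(L)$.

After permuting coordinates, $L=L_A=\{(z,(1,z)A):z\in\mathbb R^d\}$ for a real $(d+1)\times m$ matrix $A$. Writing $x=(p',q')\in\mathbb R^{d+1}\times\mathbb R^m$, we have
$$\delta(x)\asymp|Aq'+p'|.\tag{2}$$
Thus $\kappa(L)$ is the usual Diophantine exponent of $A$.

**Problem 1.3.** Describe the strongly extremal subspaces in terms of $A$. How much smaller is their set than that of the extremal subspaces?

Kleinbock [K1] raised this problem and noted that it was open except for hyperplanes.

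There is a uniform counterpart. A point $y$ is *singular* if, for every $\varepsilon>0$ and all large $Q$, some nonzero $x\in\mathbb Z^{n+1}$ satisfies $|q|\le Q$ and $|\ell_y(x)|\le\varepsilon Q^{-n}$. We call $L$ *$n$-singular* if this holds with $\delta(x)$ in place of $|\ell_y(x)|$. By (2), this is the $n$-singularity of $A$ in the sense of [DX]. It clearly implies that every point of $L$ is singular.

**Problem 1.4.** If every point of $L$ is singular, must $L$ be $n$-singular?

### 1.3 Known results

**Theorem (Kleinbock–Margulis 1998, Kleinbock 2003).** *A manifold which is nondegenerate in $\mathbb R^n$ is strongly extremal* [KM]. *A manifold which is nondegenerate in $L$ is extremal, or strongly extremal, if and only if $L$ is* [K1].

Kleinbock also gave criteria for these properties of $L$ [K1, K2]. They involve integer multivectors of higher degree, and he asked whether vectors alone suffice for the ordinary exponent.

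**Theorem (Simmons; Huang 2024).** *$L$ is extremal if and only if $\kappa(L)\le n$. The non-extremal subspaces form a set of Hausdorff dimension $(d+1)(m-1)+1$.*

Huang's proof [Hu] uses the large sieve. He reports that Simmons had proved the criterion in an unpublished note, by showing that the multivectors are redundant. A similar argument appears in Shah and Yang [SY, Lemma 3.4]. For fixed weights, Datta and Shao [DS] estimate such multivectors under a weighted Diophantine hypothesis on the matrix.

In the multiplicative setting, the answer is known for hyperplanes. For $a\in\mathbb R^k$, let $w(a)$ be the supremum of the $w$ such that $\operatorname{dist}(ba,\mathbb Z^k)\le b^{-w}$ for infinitely many integers $b\ge1$.

**Theorem (Kleinbock [K1, K2], Zhang [Zh]).** *Let $L$ be the hyperplane $y_n=a_0+\sum_{i=1}^{n-1}a_iy_i$, where exactly $s$ of $a_1,\dots,a_{n-1}$ are nonzero. Almost everywhere on $L$,*
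$$\omega=\max(n,w(a)),\qquad\omega^\times=\max\Big(n,\frac{n\,w(a)}{s+1}\Big).\tag{3}$$

**Theorem (Datta–Xu [DX]).** *Either every point of $L$ is singular, or almost no point is. Problem 1.4 has a positive answer if all rows, or all columns, of $A$ are rational multiples of one of them.*

### 1.4 Main results

The theorems are numbered according to the sections in which they are proved.

**Theorem 4.1.** *Let $M$ be a manifold which is nondegenerate in $L$, for instance $L$ itself. For almost every $y\in M$ we have, for all gauges $F$ simultaneously,*
$$\omega_F(y)=\max(n,\kappa_F(L)).$$

We denote this value by $\omega_F(L)$. We claim no novelty for the gauge $n\max t_i$, which is the setting of [Hu, SY]. The gauge $\sum t_i$ answers the first part of Problem 1.3.

**Corollary 4.2.** *The subspace $L_A$ is strongly extremal if and only if, for every $\varepsilon>0$, the inequality*
$$|Aq'+p'|\le\Big(\prod_{i=1}^d\max(1,|p'_i|)\prod_{j=1}^m\max(1,|q'_j|)\Big)^{-1-\varepsilon}$$
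*has finitely many solutions $p'=(p'_0,\dots,p'_d)\in\mathbb Z^{d+1}$, $q'\in\mathbb Z^m$.*

The next two theorems answer the second part. Dimensions are taken in the space of $d$-dimensional affine subspaces, which has dimension $(d+1)m$.

**Theorem 5.1.** *If $m\ge2$, the joint spectrum of $(\omega(L),\omega^\times(L))$ is*
$$\{(v,v^\times)\in[n,\infty]^2:\ v\le v^\times\le nv\}.$$

**Theorem 5.2.** *For $n<v<\infty$,*
$$\dim_H\{L:\omega^\times(L)\ge v\}=(d+1)(m-1)+\frac{2n}{n+v}.$$
*The subspaces which are not strongly extremal form a set of dimension $(d+1)(m-1)+1$, and so do the extremal subspaces among them. If $m\ge2$, this remains true inside every nonempty open set.*

By contrast, (3) shows that an extremal hyperplane which is not strongly extremal is parallel to a coordinate axis.

Finally, we solve Problem 1.4 for all $n$ and $d$.

**Theorem 6.1.**

1. *If $m\le2$, every point of $L$ is singular if and only if $L$ is $n$-singular.*
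2. *For all $m\ge3$ and $d\ge1$, there is a subspace $L$ which is not $n$-singular and all of whose points are singular.*

### 1.5 Plan of the paper

Section 2 collects known tools. Section 3 contains the new one, which passes from multivectors to vectors for an arbitrary gauge. Theorem 4.1 is proved in Section 4, Theorems 5.1 and 5.2 in Section 5, and Theorem 6.1 in Section 6.

## 2. Tools

### 2.1 Geometry of numbers

If $B\subset L$ is bounded and affinely spans $L$, then
$$\sup_{y\in B}|\ell_y(x)|\asymp\delta(x),\tag{4}$$
since both sides are seminorms with kernel $N(L)$.

By Minkowski's theorem, a lattice of rank $j$ and covolume $V$ has a nonzero vector of norm at most $\sqrt j\,V^{1/j}$.

For a rational subspace $W\subset\mathbb R^{n+1}$ and a Euclidean structure, let $\operatorname{cov}(W)$ be the covolume of $W\cap\mathbb Z^{n+1}$, with $\operatorname{cov}(0)=1$. For the standard structure this is the height $H(W)$. For any structure one has the classical inequality (see [Sc] for heights)
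$$\operatorname{cov}(W\cap W')\operatorname{cov}(W+W')\le\operatorname{cov}(W)\operatorname{cov}(W').\tag{5}$$

### 2.2 Quantitative nondivergence

Let $e_0,\dots,e_n$ be the canonical basis, and put $U_yx=(\ell_y(x),q)$. Let $\mathcal W$ be the set of nonzero products $x_1\wedge\dots\wedge x_j$ with $x_i\in\mathbb Z^{n+1}$ and $1\le j\le n+1$.

**Proposition 2.1 (Kleinbock–Margulis, Kleinbock).** *Let $f$ be nondegenerate in $L$ at $z_0$. There are a ball $V$ centred at $z_0$ and constants $C,\alpha>0$ such that $f(V)$ is bounded and affinely spans $L$, and the following holds. If $g\in\mathrm{GL}_{n+1}(\mathbb R)$ and $0<\rho\le1$ satisfy*
$$\sup_{z\in V}\|gU_{f(z)}\mathbf w\|\ge\rho\quad\text{for all }\mathbf w\in\mathcal W,$$
*then, for $0<\varepsilon\le\rho$, the set of $z\in V$ such that $gU_{f(z)}\mathbb Z^{n+1}$ has a nonzero vector of norm less than $\varepsilon$ has measure at most $C(\varepsilon/\rho)^\alpha$.*

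This is [K2, Theorem 2.2], combined with Lemmas 1.1 and 1.2 there. These lemmas apply because the coordinates of $gU_y\mathbf w$ are affine in $y$.

### 2.3 Hausdorff dimension

**Proposition 2.2 (Jarník [Ja]).** *For $u\ge1/k$, the points $a$ of any nonempty open subset of $\mathbb R^k$ with $w(a)\ge u$ form a set of dimension $(k+1)/(u+1)$. On irrational real numbers, $w$ takes every value in $[1,\infty]$.*

**Proposition 2.3 (see [Fe, 2.10.25]).** *If the fibres of $E\subset\mathbb R^a\times\mathbb R^b$ above a nonempty set $X\subset\mathbb R^a$ have full measure in $\mathbb R^b$, then $\dim_HE\ge b+\dim_HX$.*

## 3. A new tool

Fix a gauge $F$ and $u\ge1$. For $t\in[0,\infty)^n$, put
$$a_t=\operatorname{diag}(e^{-t_1},\dots,e^{-t_n}),\qquad g_t=\operatorname{diag}(e^{uF(t)},a_t).$$

**Proposition 3.1.** *Let $B\subset\mathbb R^n$ be bounded. Suppose that, for some $c_1>0$,*
$$\sup_{y\in B}|\ell_y(x)|\ge c_1H_F(q)^{-u}\quad\text{for all }x\in\mathbb Z^{n+1}\smallsetminus\{0\}.\tag{6}$$
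*Then there is $c_2\in(0,1)$ such that $\sup_{y\in B}\|g_tU_y\mathbf w\|\ge c_2$ for all $t\in[0,\infty)^n$ and $\mathbf w\in\mathcal W$.*

**Remark 3.2.** For equal weights, the reduction from multivectors to vectors is due to Simmons and to Shah and Yang. The vector need not be small at the same time $t$ as the multivector. With equal weights, changing the time multiplies all sides of the box containing $q$ by one scalar. For a general box this may push some sides below $1$, where $\Pi$ stops decreasing. We move instead along the segment from $t$ to $0$.

*Proof.* Choose $c_2\in(0,1)$ so that $\varepsilon=\sqrt n\,c_2^{1/n}<\min(1,c_1)$. Suppose that the conclusion fails for some $t$ and $\mathbf w=x_1\wedge\dots\wedge x_j$. Let $W$ be the span of the $x_i$, and let $\pi(p,q)=q$, viewed in the span of $e_1,\dots,e_n$. Since $U_yx=\pi x+\ell_y(x)e_0$,
$$U_y\mathbf w=\pi\mathbf w+e_0\wedge\mathbf w_y,\qquad \mathbf w_y=\sum_{i=1}^j(-1)^{i-1}\ell_y(x_i)\bigwedge_{k\ne i}\pi x_k.$$
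For $s\in[0,1]$ we therefore have $\|g_{st}U_y\mathbf w\|^2=h(s)^2+k_y(s)^2$, where
$$h(s)=\|a_{st}\pi\mathbf w\|,\qquad k_y(s)=e^{suF(t)}\|a_{st}\mathbf w_y\|.$$
In $k_y(s)$, the coordinate of $\mathbf w_y$ indexed by $I\subset\{1,\dots,n\}$ is multiplied by $\exp\big(s(uF(t)-\sum_{i\in I}t_i)\big)$. As $uF(t)\ge\sum t_i$, the function $k_y$ is nondecreasing. Hence
$$k_y(s)<c_2\qquad(y\in B,\ 0\le s\le1).\tag{7}$$

If $\pi\mathbf w=0$, then $e_0\in W$ and $U_y\mathbf w=\mathbf w$. This gives $k_y(0)=\|\mathbf w\|\ge1$, contrary to (7). So $\pi$ is injective on $W$, $j\le n$, and $h(0)\ge1$. Since $h(1)<c_2$, there is $s$ with $h(s)=c_2$.

Take a basis $z_1,\dots,z_j$ of $W$ such that the vectors $a_{st}\pi z_i$ are orthonormal. Then $\mathbf w=\pm c_2\,z_1\wedge\dots\wedge z_j$, so
$$k_y(s)=c_2\,e^{uF(st)}\Big(\sum_i\ell_y(z_i)^2\Big)^{1/2}.$$
By (7) and the Cauchy–Schwarz inequality,
$$|\ell_y(x)|\le e^{-uF(st)}\|a_{st}q\|\qquad(y\in B,\ x=(p,q)\in W).\tag{8}$$

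The vectors $a_{st}\pi x_i$ generate a lattice of covolume $c_2$. Minkowski's theorem gives a nonzero $x\in W\cap\mathbb Z^{n+1}$ with $\|a_{st}q\|\le\varepsilon$. Then $|q_i|\le e^{st_i}$ and $st_i\ge0$, so $H_F(q)\le e^{F(st)}$. Now (8) gives $\sup_B|\ell_y(x)|\le\varepsilon H_F(q)^{-u}$, which contradicts (6). ∎

## 4. Diophantine exponents of an affine subspace

We prove Theorem 4.1 by two inequalities, first for a fixed gauge.

### 4.1 Lower bound for the exponent

Let $y\in L$. Since $|\ell_y(x)|\le\|(1,y)\|\,\delta(x)$, we have $\omega_F(y)\ge\kappa_F(L)$.

Choose $t$ with $F(t)=\sum t_i=1$. For $T>0$, Minkowski's theorem on linear forms gives a nonzero integer $x$ with $|q_i|\le e^{Tt_i}$ and $|\ell_y(x)|<e^{-T}\le H_F(q)^{-1}$. As $T\to\infty$, we obtain either infinitely many such $x$, or one with $\ell_y(x)=0$, whose multiples can then be used. Hence $\omega_F(y)\ge n$.

### 4.2 Upper bound for the exponent

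We may assume that $\kappa_F(L)<\infty$. Let $u>\max(1,\kappa_F(L)/n)$. Take a local parametrization $f$ of $M$ and a ball $V$ as in Proposition 2.1. Countably many sets $f(V)$ cover almost all of $M$.

The space $N(L)$ contains no nonzero integer vector, since the multiples of such a vector would make $\kappa_F(L)$ infinite. The choice of $u$ and (4) therefore give (6) with $B=f(V)$.

Fix $\gamma>0$ and put $\eta=\gamma/(2+2n\gamma)$. By Proposition 3.1, we can apply Proposition 2.1 with $g=g_t$, $\rho=c_2$ and $\varepsilon=e^{-\eta\sum t_i}$, for all but finitely many $t\in\mathbb N^n$. The resulting measures are summable. By the Borel–Cantelli lemma, for almost every $z\in V$, the point $y=f(z)$ satisfies
$$\|g_tU_yx\|\ge e^{-\eta\sum t_i}\qquad(x\in\mathbb Z^{n+1}\smallsetminus\{0\})\tag{9}$$
for all but finitely many $t\in\mathbb N^n$.

Let $x=(p,q)$ be an integer vector with $|q|$ large. Put
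$$\tau_i=\log^+|q_i|,\qquad T=\sum\tau_i,\qquad t_i=\lceil\tau_i+\gamma T\rceil.$$
The right side of (9) is $\gg e^{-\gamma T/2}$, while the last $n$ coordinates of $g_tU_yx$ are at most $e^{-\gamma T}$ in absolute value. For large $T$ the first coordinate is therefore at least $e^{-\gamma T}$ in absolute value, that is,
$$|\ell_y(x)|\ge e^{-uF(t)-\gamma T}.$$
By homogeneity and uniform continuity on compact sets, $F(t)\le F(\tau)+\lambda(\gamma)T$ for large $T$, where $\lambda(\gamma)\to0$ as $\gamma\to0$. Since $T\le F(\tau)=\log H_F(q)$, we obtain
$$|\ell_y(x)|\ge H_F(q)^{-u-u\lambda(\gamma)-\gamma}.$$
Only finitely many $x$ with bounded $q$ satisfy $|\ell_y(x)|\le1$. Letting $\gamma$ and $u$ decrease along sequences gives $\omega_F(y)\le\max(n,\kappa_F(L))$ almost everywhere.

### 4.3 Conclusion

If two gauges differ by at most $\varepsilon$ on the simplex, each is at most $1+\varepsilon$ times the other. The same then holds for the associated exponents $\omega_F$, and for the $\kappa_F$. The set of gauges is separable for this uniform distance. Applying the above to a countable dense family proves Theorem 4.1. Corollary 4.2 follows by (2). ∎

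**Corollary 4.3.** *Let $L'$ be a proper affine subspace of dimension at least $d$, and fix a $d$-dimensional direction in $L'$. Almost every $L\subset L'$ with this direction satisfies $\omega_F(L)=\omega_F(L')$ for all $F$.*

*Proof.* By Fubini's theorem, the exceptional set of Theorem 4.1 for $L'$ meets almost every such $L$ in a null set. ∎

## 5. Construction of subspaces with prescribed exponents

### 5.1 The joint spectrum

We prove Theorem 5.1. The inequalities are necessary by (1). Conversely, by Corollary 4.3, it suffices to treat $m=2$. Then $n\ge3$.

By Proposition 2.2, choose irrational numbers $\xi,\eta$ with $w(\xi)=v^\times/n$ and $w(\eta)=v$. Put
$$L=\{y:\ y_1=\xi,\ \ y_n=\eta(y_1+\dots+y_{n-1})\}.$$
With $e_*=e_1+\dots+e_{n-1}$, the space $N(L)$ is the sum of the lines spanned by $e_1-\xi e_0$ and $e_n-\eta e_*$. They lie in independent rational planes. The ordinary exponent of such a sum is the larger of the two exponents, by the simplest case of Guillot's theorem [Gu, Theorem 4.1]. We also need the multiplicative exponent, so we compute both directly.

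**Lemma 5.3.** *We have $\kappa(L)=\max(w(\xi),w(\eta))$ and $\kappa^\times(L)=\max(nw(\xi),w(\eta))$.*

*Proof.* Every integer vector is uniquely of the form $x=ae_0+be_1+ce_*+ke_n+r$, with $a,b,c,k\in\mathbb Z$ and $r$ an integer combination of $e_3,\dots,e_{n-1}$. Comparing kernels gives
$$\delta(x)\asymp\max(|a+b\xi|,\,|c+k\eta|,\,|r|).$$
Let $x\ne0$ with $\delta(x)$ sufficiently small. Then $r=0$ and $q=(b+c,c,\dots,c,k)$. Moreover, either $c=k=0$, or both are nonzero and $|c|\asymp|k|$.

If $c=k=0$, then $\Pi(q)=|q|=|b|$. If $a=b=0$, then $|q|\asymp|k|$ and $\Pi(q)\asymp|k|^n$. These two families give the lower bounds.

For the upper bounds, we may assume that $w(\xi)$ and $w(\eta)$ are finite. Let $\varepsilon>0$.

- *First case: $|b|>|c|/2$.* Then $\Pi(q)\ge|q|\ge|b|/2$ and $\delta(x)\gg|b|^{-w(\xi)-\varepsilon}$.
- *Second case: $|b|\le|c|/2$.* Then $c\neq0$, since otherwise $x=0$, and $|b+c|\asymp|c|$. So $|q|\asymp|k|$, $\Pi(q)\asymp|k|^n$ and $\delta(x)\gg|k|^{-w(\eta)-\varepsilon}$.

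The upper bounds follow. ∎

Since $v^\times/n\le v\le v^\times$, Theorem 4.1 gives $\omega(L)=v$ and $\omega^\times(L)=v^\times$. This proves Theorem 5.1. ∎

### 5.2 Upper bound for the dimension

We turn to Theorem 5.2, and put $D=(d+1)(m-1)$. It is enough to consider the subspaces $L_A$ with $A$ in a bounded set.

Let $1<u<v/n$. If $\omega^\times(L_A)\ge v$, Theorem 4.1 gives infinitely many $x$ with
$$|Aq'+p'|\le\Pi(q)^{-u},\qquad q'\ne0.$$
Such $x$ satisfy $|x|\asymp|q|\asymp|q'|$. For each of them, $A$ lies within $O(\rho_x)$ of an affine space of dimension $D$, where $\rho_x=|q|^{-1}\Pi(q)^{-u}$. These matrices are covered by $O(\rho_x^{-D})$ balls of radius $\rho_x$.

There are $O(|q|)$ values of $p$ for each $q$. Hence, for $2/(1+u)<s<1$,
$$\sum_x\rho_x^{-D}\rho_x^{D+s}\ll\sum_{q\ne0}|q|^{1-s}\Pi(q)^{-us}\le\sum_q\Pi(q)^{1-s(1+u)}<\infty.$$
The dimension is thus at most $D+s$, and in the limit at most $D+2n/(n+v)$. Taking a union over a sequence of $v$ decreasing to $n$, the subspaces which are not strongly extremal have dimension at most $D+1$.

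### 5.3 Lower bound for the dimension

Fix the last column $a\in\mathbb R^{d+1}$ of $A$. Then $L_A$ lies in the hyperplane $y_n=a_0+\sum_{i=1}^da_iy_i$. By Corollary 4.3 and Fubini's theorem, for almost every choice of the other $D$ entries, the exponents of $L_A$ are given by (3).

Take $a=(\xi,0,\dots,0)$. These exponents are then $\max(n,w(\xi))$ and $nw(\xi)$. Propositions 2.2 and 2.3, applied to the set $w(\xi)\ge v/n$, give the lower bound $D+2n/(n+v)$. The set $1<w(\xi)\le n$ has dimension $1$. It gives a set of dimension at least $D+1$ of subspaces which are extremal but not strongly extremal.

Suppose finally that $m\ge2$, so that $d+1<n$. Take $a$ with all coordinates nonzero and $d+1<w(a)\le n$. Then (3) gives $\omega=n<\omega^\times$. By Proposition 2.2, these $a$ form a set of dimension $1$ in every nonempty open subset of $\mathbb R^{d+1}$. Proposition 2.3 holds equally for fibres of full measure in a fixed ball, and gives the local statement. ∎

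## 6. Subspaces all of whose points are singular

### 6.1 Codimension at most two

We prove part 1 of Theorem 6.1. For a rational subspace $W$ of dimension $j\ge1$ and for $Q\ge1$, put
$$\theta(W)=\max_{x\in W\smallsetminus\{0\}}\frac{\delta(x)}{\|x\|},\qquad \Delta_W(Q)=H(W)Q^{-j}\max\big(1,\theta(W)Q^{n+1}\big).$$
Set $\Delta_0=1$. If $W$ is spanned by a primitive vector $x$, then $\Delta_W(Q)=\max(\|x\|/Q,\ Q^n\delta(x))$. If $j>m$, then $\theta(W)=1$ and $\Delta_W\ge1$.

**Lemma 6.2.** *There is $c_3\ge1$ such that $\Delta_{W\cap W'}\Delta_{W+W'}\le c_3\Delta_W\Delta_{W'}$ for all $W,W'$ and $Q$. If every point of $L$ is singular, then $\inf_W\Delta_W(Q)\to0$ as $Q\to\infty$.*

*Proof.* Let $B\subset L$ be a ball given by Proposition 2.1 for an isometric parametrization of $L$. Put $g=\operatorname{diag}(Q^n,Q^{-1},\dots,Q^{-1})$. Uniformly for $y\in B$ and $Q\ge1$,
$$\|gU_yx\|^2\asymp Q^{-2}\|x\|^2+Q^{2n}\ell_y(x)^2.$$
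For the quadratic form on the right, the squared covolume of $W$ is
$$P_W(y)=H(W)^2Q^{-2j}\big(1+Q^{2n+2}\|\ell_y|_W\|^2\big).$$
By (4), $\sup_BP_W\asymp\Delta_W(Q)^2$. The $P_W$ are polynomials of degree at most $2$ on $L$. For two such polynomials, compactness gives $\sup_B|P|\sup_B|P'|\ll\sup_B|PP'|$. The first assertion now follows from (5).

Suppose that $\inf_W\Delta_W(Q)$ stays bounded below along a sequence $Q\to\infty$. By Proposition 2.1, for some $\varepsilon>0$ and each of these $Q$, the lattice $gU_y\mathbb Z^{n+1}$ has no nonzero vector shorter than $\varepsilon$ for at least half of $B$. Some $y$ has this property for infinitely many of these $Q$, and this $y$ is not singular. ∎

Let $m\le2$. Suppose that all points of $L$ are singular and that $L$ is not $n$-singular. Then $N(L)$ contains no nonzero integer vector. There are also $c\in(0,1)$ and arbitrarily large $Q$ such that
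$$\max(\|x\|/Q,\ Q^n\delta(x))\ge c\qquad(x\in\mathbb Z^{n+1}\smallsetminus\{0\}).\tag{10}$$
Put $\varepsilon=\min(c^2/8,1/c_3)$. Choose such a $Q$ so large that $\inf_W\Delta_W(Q')<\varepsilon$ for all $Q'\ge Q$.

Take $W$ with $\Delta_W(Q)<\varepsilon$. By (10), $W$ is not a line, so it is a plane. Writing $H=H(W)$ and $\theta=\theta(W)>0$, we have
$$H<\varepsilon Q^2,\qquad\theta H<\varepsilon Q^{1-n}.\tag{11}$$
Since $\Delta_W$ tends to infinity, there is $Q'>Q$ with $\Delta_W(Q')=\varepsilon$. Take $W'$ with $\Delta_{W'}(Q')<\varepsilon$. Then $W'\ne W$ and $1\le\dim W'\le2$.

We claim that $W\cap W'$ is a line with $\Delta_{W\cap W'}(Q')\le\varepsilon$. This is clear if $W'\subset W$. Otherwise $\dim(W+W')\ge3$, and Lemma 6.2 gives $\Delta_{W\cap W'}(Q')\le c_3\varepsilon^2\le\varepsilon<1$. The intersection is then nonzero, which proves the claim.

We thus have a nonzero integer vector $x\in W$ with $\delta(x)\le\varepsilon Q^{-n}$. By (10), $\|x\|\ge cQ$. Complete $z=x/\|x\|$ to an orthonormal basis $z,z'$ of $W$. Then
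$$\delta(z)\le\frac{\varepsilon}{cQ^{n+1}},\qquad\delta(z')\le\theta.$$
Minkowski's theorem in $W$ gives a nonzero integer vector $x'=sz+s'z'$ with $|s|\le cQ/4$ and $|s'|\le4H/(cQ)$. By (11),
$$\frac{\|x'\|}Q\le\frac c4+\frac{4\varepsilon}c<c,\qquad Q^n\delta(x')\le\frac\varepsilon4+\frac{4\varepsilon}c<c.$$
This contradicts (10). ∎

### 6.2 Construction of a line

We turn to part 2, so that $n\ge4$. Producing singular vectors from good approximations at alternating scales goes back to Khintchine [Kh]. Here we leave gaps between the scales of two numbers $\alpha,\beta$. A third number $\xi$ fills the gaps, but only through integer vectors which depend on the point of $L$.

Put $X_k=2^{k!}$ and $Y_k=X_{k+1}^{n-1/2}$. These are powers of $2$, and $X_{k+1}<Y_k<X_{k+2}$ for $k\ge2n$. With all sums over $k\ge2n$, define
$$\alpha=\sum_{k\text{ odd}}\Big(\frac1{X_k}+\frac1{Y_k}\Big),\qquad\beta=\sum_{k\text{ even}}\Big(\frac1{X_k}+\frac1{Y_k}\Big),\qquad\xi=\sum_k\frac1{Y_k}.$$
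Let $\zeta_k=\alpha$ for $k$ odd and $\zeta_k=\beta$ for $k$ even. For $k>2n$, truncating the series gives
$$\zeta_k=\frac{r_k}{X_k}+\varepsilon_k,\qquad\xi=\frac{s_k}{Y_{k-1}}+\varepsilon_k',\qquad\frac1{Y_k}\le\varepsilon_k,\varepsilon_k'\le\frac2{Y_k},\tag{12}$$
where $r_k,s_k$ are integers, $r_k$ is odd and $0<r_k<X_k$. We take $k$ large, so that $X_k\le Y_{k-1}\le X_{k+1}^{1/8}$.

Consider the line $L_0=\{(\xi,z,z\alpha,z\beta):z\in\mathbb R\}\subset\mathbb R^4$. On it, $\ell_y=\varphi+z\psi$, where
$$\varphi(x)=p+q_1\xi,\qquad\psi(x)=q_2+q_3\alpha+q_4\beta.$$

**Lemma 6.3.** *For every $y\in L_0$ and all large $Q$, some nonzero $x\in\mathbb Z^5$ satisfies $|q|\le Q$ and $|\ell_y(x)|\ll_yQ^{-n-1/4}$.*

*Proof.* By (12), there are two integer vectors $x_k,x'_k$ with disjoint supports such that
$$|x_k|=X_k,\quad\ell_y(x_k)=zX_k\varepsilon_k,\qquad|x_k'|=Y_{k-1},\quad\ell_y(x_k')=Y_{k-1}\varepsilon_k'.$$

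- *First case: $X_k\le Q\le X_{k+1}^{1/2}$.* Then $|\ell_y(x_k)|\ll X_{k+1}^{1-n}\le Q^{2-2n}$, which suffices.
- *Second case: $X_{k+1}^{1/2}\le Q\le X_{k+1}$.* Put $R=\lfloor Q/Y_{k-1}\rfloor\ge1$. By Dirichlet's theorem, there are integers $i,j$, not both zero and at most $R$ in absolute value, such that $x=ix_k+jx_k'$ satisfies
$$|\ell_y(x)|\le\frac{\max(|\ell_y(x_k)|,|\ell_y(x_k')|)}{R}\ll\frac{Y_{k-1}^2}{QY_k}\le\frac{X_{k+1}^{3/4-n}}{Q}\le Q^{-n-1/4}.$$
The supports being disjoint, $0<|x|\le Q$. ∎

**Lemma 6.4.** *Let $Q_k=Y_k^{1/n}$, with $k$ large. Every nonzero $x\in\mathbb Z^5$ with $|q|\le Q_k$ satisfies $\max(|\varphi(x)|,|\psi(x)|)\ge Q_k^{-n}$.*

*Proof.* Note that $Q_kX_k<X_{k+1}$. If $(p,q_1)\ne0$, write
$$\varphi(x)=\frac{pY_{k-1}+q_1s_k}{Y_{k-1}}+q_1\varepsilon_k'.$$
The last term is $o(1/Y_{k-1})$. If the numerator is nonzero, then $|\varphi(x)|\ge1/(2Y_{k-1})\ge1/Y_k$. If it is zero, then $q_1\ne0$ and $|\varphi(x)|\ge\varepsilon_k'\ge1/Y_k$.

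Otherwise $\psi(x)=q_2+a\zeta_k+b\zeta_{k+1}$ with $(q_2,a,b)\ne0$ and $|a|,|b|\le Q_k$. If $b=0$, the same argument applies with denominator $X_k$. If $b\ne0$, then
$$X_k\psi(x)\equiv\frac{bX_kr_{k+1}}{X_{k+1}}+X_k(a\varepsilon_k+b\varepsilon_{k+1})\pmod1.$$
The first term is not an integer, since $r_{k+1}$ is odd and $0<|b|X_k<X_{k+1}$. The second is at most $4X_{k+1}/Y_k=o(1/X_{k+1})$ in absolute value. Hence $|\psi(x)|\ge1/(2X_kX_{k+1})\ge1/Y_k$. ∎

### 6.3 Passage to all dimensions and conclusion

By Lemma 6.3, every point of $L'=L_0\times\mathbb R^{n-4}$ is singular in $\mathbb R^n$. For $b,b'\in[0,1]^{n-4}$, consider the line
$$L_1=\{(\xi,z,z\alpha,z\beta,b+zb'):z\in\mathbb R\}\subset L'.$$
Let $q''$ denote the last $n-4$ coordinates of $x$. Then
$$\delta_{L_1}(x)\asymp\max\big(|\varphi(x)+q''\cdot b|,\ |\psi(x)+q''\cdot b'|\big).$$
For an integer $x$ with $q''\ne0$, this maximum is at most $|x|^{-n}$ on a set of $(b,b')$ of measure $O(|x|^{-2n})$, and it vanishes only on a null set. Since $2n>n+1$, these measures are summable. We can therefore fix $(b,b')$ such that $\delta_{L_1}(x)\gg|x|^{-n}$ whenever $q''\ne0$.

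If $\delta_{L_1}(x)\le1$, then $|x|\ll\max(1,|q|)$. Using Lemma 6.4 when $q''=0$, we obtain $\delta_{L_1}(x)\gg Q_k^{-n}$ for all nonzero integer $x$ with $|q|\le Q_k$. So $L_1$ is not $n$-singular.

For $1\le d\le n-3$, choose any $L$ of dimension $d$ with $L_1\subset L\subset L'$. All its points are singular. Since $\delta_L\ge\delta_{L_1}$, it is not $n$-singular. This completes the proof of Theorem 6.1. ∎
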